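# Inductive systems for symmetric groups and cells of tilting modules

Claude

*Autonomous unpublished manuscript*

Abstract. An inductive system is a family of $p$-modular irreducible representations of the symmetric groups which reproduces itself under restriction from $S_n$ to $S_{n-1}$. We classify the indecomposable inductive systems for every prime $p$, and thereby the primitive ideals in the modular group algebra of the finitary symmetric group. The proof also classifies the cells and the prime thick tensor ideals of tilting modules for $GL_N$, for all $N$ and $p$.

## 1 Introduction

Let $F$ be an algebraically closed field of characteristic $p>0$, and let $D^\lambda$ be the irreducible $FS_n$-module labeled by the $p$-regular partition $\lambda$. Kleshchev's branching theorems describe the socle of $D^\lambda|_{S_{n-1}}$ and some of its composition factors. They show that the restriction is irreducible exactly for the Jantzen-Seitz partitions (JS-partitions), whose cores and weights were determined by Bessenrodt and Olsson [6]. No rule is known which gives all the composition factors.

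Zalesskii [26] introduced an asymptotic form of the branching problem. An *inductive system* consists of a non-empty set $\Phi_n$ of irreducible $FS_n$-modules for each $n$, such that $\Phi_{n-1}$ is the set of composition factors of the restrictions of the modules in $\Phi_n$. Inductive systems correspond to the semiprimitive ideals of $FS_\infty$, where $S_\infty=\bigcup_n S_n$, and the indecomposable ones correspond to the primitive ideals.

In characteristic $0$ the ideals were determined by Formanek and Lawrence [15]. In characteristic $p$ the minimal inductive systems, that is, the maximal ideals, were found by Baranov and Kleshchev [3] for $p>2$, and recently by Coulembier [10] for $p=2$. Further systems arise from symmetric tensor categories [9].

There is a parallel problem for the tilting modules of a reductive group. Two indecomposable tilting modules lie in the same *cell* if each is a summand of the tensor product of the other with a tilting module. For quantum groups the cells were found by Ostrik [24]. Andersen [2] studied them in characteristic $p$ and worked out cases of small rank. Achar, Hardesty and Riche [1] proposed a conjectural picture in terms of nilpotent orbits and their centralizers.

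In this paper we classify the indecomposable inductive systems, and the cells for $GL_N$, with no restriction on $p$. Consider sequences $(a_1,a_2,\ldots)$ of integers with $1\le a_j\le p$ and $a_j=1$ for almost all $j$. The *degree* of such a sequence is $\prod_j a_j$. A *symbol of degree $N$* is a finite multiset of such sequences whose degrees add up to $N$. It is *regular* if $a_1<p$ in each of its sequences. Our main results are the following.

- The prime thick tensor ideals of tilting modules for $GL_N$ are labeled by the symbols of degree $N$. The cells are labeled by those symbols in which no sequence is repeated (Theorem 4.3).
- The non-zero primitive ideals of $FS_\infty$ are labeled by the pairs consisting of a non-empty regular symbol and a $p$-regular partition. Every inductive system is a finite union of indecomposable ones (Theorem 5.2 and Corollary 5.3).

Each indecomposable system comes with an explicit family of partitions generating it. We do not determine all inclusions between the systems. The sequences allowed in a regular symbol also index the simple objects of the higher Verlinde categories of [5], but we make no use of this.

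The key step is in section 3. To a $p$-core of a special shape we attach a product $Z$ of general linear groups, and we show that a specialization of characters sends each indecomposable tilting character with this core to an indecomposable tilting character of $Z$ or to zero. For the Steinberg core this is a case of Donkin's tensor product formula [11]. In general it is an analogue, for a bounded number of rows and unbounded weight, of Turner's theorem on RoCK blocks [25].

The proof depends on the imaginary Schur-Weyl duality of Kleshchev and Muth [21]. The specialization is modeled on the theory of extremal weight modules [4], and the double coset argument in 3.3 is of the kind used by Evseev [13]. For earlier work on the supports of tilting modules in type $A$, which enter in 3.1, see [17]. In section 4 we iterate the result of section 3. In section 5 we return to the symmetric groups, and we also show that every regular cell contains a JS-partition.

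## 2 Preliminaries

A subset $\Phi$ of a preordered set $X$ is called *closed* if it contains everything below any of its elements. It is called a *prime* of $X$ if it is non-empty and closed, and any two of its elements have a common upper bound in $\Phi$. A subset *generates* $\Phi$ if $\Phi$ is the smallest closed set containing it.

We use two elementary facts. The primes of a product are the products of primes. For $Y\subseteq X$, the primes of $Y$ correspond bijectively to those primes $\Phi$ of $X$ which are generated by $\Phi\cap Y$.

For $p$-regular partitions we write $\mu\preceq\lambda$ if $D^\mu$ is a composition factor of the restriction of $D^\lambda$ to $S_{|\mu|}$. Thus an inductive system is a non-empty closed set of $p$-regular partitions without maximal elements. It is *proper* if it does not contain all $p$-regular partitions, and *indecomposable* if it is not the union of two smaller systems.

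**Theorem 2.1** *[26] Associate to an ideal $I$ of $FS_\infty$ the irreducible modules of the algebras $FS_n/(I\cap FS_n)$. This gives an anti-isomorphism from the poset of proper semiprimitive ideals to the poset of inductive systems.*

The zero ideal is semiprimitive [14], so it corresponds to the system of all $p$-regular partitions.

For tilting modules we refer to [18, II.E]. Let $X_N$ be the set of dominant weights $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\mathbb Z^N$ of $GL_N=GL(V)$. We denote by $\nabla(\lambda)$ the dual Weyl module, by $\chi(\lambda)$ its character, and by $T(\lambda)$ the indecomposable tilting module. Write
$$\mu\le\lambda\quad\text{if }T(\lambda)\text{ is a summand of }T(\mu)\otimes Q\text{ for some tilting module }Q .$$
The equivalence classes of this preorder are the *cells*. Clearly $\mu\le\mu+\eta$ for $\eta\in X_N$, and $\lambda+b:=(\lambda_1+b,\dots,\lambda_N+b)$ lies in the cell of $\lambda$ for all $b\in\mathbb Z$. For a product of general linear groups the same definition gives the product preorder.

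The thick tensor ideals of tilting modules correspond to the complements of the closed subsets of $X_N$. A proper ideal is *prime* if it contains $T\otimes T'$ only when it contains $T$ or $T'$. Since $T$ is a summand of $T\otimes T^*\otimes T$, the common upper bounds of $\lambda$ and $\mu$ are the weights in the ideal generated by $T(\lambda)\otimes T(\mu)$. Hence the prime ideals correspond to the primes of $X_N$.

We use the standard notation $s_\lambda$, $e_\lambda$, $h_\lambda$, $\omega$ and $\langle\,,\rangle$ for symmetric functions, and $\Delta$ denotes the coproduct. The conjugate of $\lambda$ is $\lambda'$, and $\trianglelefteq$ is the dominance order. Let $\ell_\lambda$ be the symmetric function given by the characters of the irreducible $GL_N$-modules of highest weight $\lambda$.

**Theorem 2.2** *[11], [12]*

*(i) There are symmetric functions $t_\lambda$ which specialize in $N$ variables to $\operatorname{ch}T(\lambda)$ if the partition $\lambda$ has at most $N$ parts, and to $0$ otherwise. The bases $(t_\lambda)$ and $(\omega\ell_{\lambda'})$ are dual.*

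*(ii) If $\lambda$ is $p$-regular, then $T(\lambda)$ is a summand of $V^{\otimes|\lambda|}$, and $t_\lambda=\sum_\gamma[S^\gamma:D^\lambda]\,s_\gamma$ corresponds to the projective cover of $D^\lambda$.*

*(iii) The weight spaces of $T(\lambda)$ for which the sum of the last $N-k$ coordinates is minimal form the $GL_k\times GL_{N-k}$-module $T(\lambda_1,\dots,\lambda_k)\boxtimes T(\lambda_{k+1},\dots,\lambda_N)$.*

For arbitrary partitions we now write $\mu\preceq\lambda$ if $t_\lambda$ occurs in $t_\mu t_\eta$ for some $\eta$. Then $\mu\preceq\mu+\eta$ for every partition $\eta$. If $\mu\preceq\lambda$, then $\mu$ has at most as many parts as $\lambda$. For partitions in $X_N$ we have $\mu\le\lambda$ if and only if $\mu\preceq\lambda+b$ for all large $b$. The next lemma is essentially known, cf. [7].

**Lemma 2.3** *(i) For $p$-regular partitions the two definitions of $\preceq$ agree.*

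*(ii) We have $\mu\preceq\lambda$ if and only if some $\ell_{\mu'}\otimes\ell_{\eta}$ occurs in $\Delta\ell_{\lambda'}$.*

**Proof.** Part (ii) follows from the duality in 2.2(i).

By 2.2(ii) and Frobenius reciprocity, the first definition says that $t_\lambda$ occurs in $t_\mu s_1^j$ for some $j$. This implies the second. Conversely, let $T(\lambda)$ be a summand of $T(\mu)\otimes T(\eta)$, where $N\ge|\lambda|$. The module $T(\eta)$ is a summand of a tensor product of exterior powers of $V$, so $T(\lambda)$ is a quotient of $T(\mu)\otimes V^{\otimes|\eta|}$. As a summand of $V^{\otimes|\lambda|}$, it is projective among the polynomial modules. Hence the quotient map splits. $\diamond$

We display $\lambda\in X_N$ on an abacus with beads at the positions $\lambda_j+N-j$. The position $r+pl$ with $0\le r<p$ lies on *runner* $r$ at *level* $l$. The *distribution* of $\lambda$ is $\nu(\lambda)=(n_0,\dots,n_{p-1})$, where $n_r$ is the number of beads on runner $r$. We write $\nu^+$ for the decreasing rearrangement of a distribution $\nu$.

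Let $K$ be the character ring of $GL_N$. Let $K_\nu$ be the span of the $\chi(\lambda)$ of distribution $\nu$, and $\mathrm{pr}_\nu$ the projection onto it. By the linkage principle every tilting module is a direct sum of parts with characters in the $K_\nu$, and there are no non-zero homomorphisms between parts with different $\nu$.

Multiplication by $\operatorname{ch}V$ equals $\sum_{r\in\mathbb Z/p}f_r$, where $f_r$ moves one bead a step forward from runner $r-1$ to runner $r$ in all possible ways. Multiplication by $\operatorname{ch}V^*$ is the sum of the reverse operators $f_r^*$. Thus $f_r$ and $f_r^*$ send $\operatorname{ch}T(\mu)$ to sums of characters $\operatorname{ch}T(\lambda)$ with $\lambda\ge\mu$. For a word $\mathbf j=(j_1,\dots,j_k)$ we put $f_{\mathbf j}=f_{j_k}\cdots f_{j_1}$.

On $\mathbb Q\otimes K=\bigwedge^N(\mathbb Q^p\otimes\mathbb Q[t^{\pm1}])$ these operators are the Chevalley generators of $\mathfrak{sl}_p[t^{\pm1}]$, with $f_r=E_{r,r-1}$ for $r\neq0$ and $f_0=E_{0,p-1}t$. The tilting characters outside a closed set span a submodule, and $\mathfrak{sl}_p$ acts locally finitely on the quotient. Therefore
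$$\text{the distributions occurring in a closed set are stable under permuting the runners.}\tag{1}$$

Let $\sigma_N\in X_N$ be the partition whose beads are the first $N$ positive integers prime to $p$. It is a $p$-core, its runner $0$ is empty, and its $j$th part is $1+\lfloor (N-j)/(p-1)\rfloor$.

**Lemma 2.4** *If $\lambda$ is $p$-regular with exactly $N$ parts, then $\sigma_N\preceq\lambda$.*

**Proof.** A *ladder* is a set of nodes $(i,j)$ on which $i+(p-1)j$ is constant. Inducing along the residues of the nodes of $\lambda$, ladder by ladder, gives a projective character whose most dominant constituent is labeled by $\lambda$ [22, §6]. So it contains $t_\lambda$. The ladders up to the one through $(N,1)$ lie entirely in $\lambda$, and they form the core $\sigma_N$. Hence $t_\lambda$ occurs in $t_{\sigma_N}s_1^j$ for some $j$. $\diamond$

We need the following consequence of the determination of the support varieties of the modules $\nabla(\lambda)$ [23, Theorem 6.2.1] and their description as rank varieties [16]. Note that all primes are good for $GL_N$.

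**Theorem 2.5** *Let $u\in\mathfrak{gl}_N$ have Jordan type $\pi$, with $u^p=0$. If $\nu(\lambda)^+\ntrianglelefteq\pi'$, then $\nabla(\lambda)$ is free over $F[u]/(u^p)$.*

Finally we recall some facts on the Khovanov-Lauda-Rouquier algebras $R_\beta$ of type $A^{(1)}_{p-1}$ over $F$ [19]. The simple roots are $\alpha_0,\dots,\alpha_{p-1}$, and $\delta$ is their sum. The *content* of a word $\mathbf j$ in the letters $0,\dots,p-1$ is $\sum_k\alpha_{j_k}$.

The algebra $R_\beta$ has an idempotent $1_{\mathbf j}$ for each word of content $\beta$. It is spanned by the elements $\psi_wy^{\mathbf a}1_{\mathbf j}$, for any fixed choice of reduced expressions of the permutations $w$. We consider only finite-dimensional modules on which the $y_k$ are nilpotent. The *multiplicity* of $\mathbf j$ in $M$ is $\dim 1_{\mathbf j}M$, and $\mathbf j$ is a *word of* $M$ if this is non-zero. The character of an induction product $M\circ M'$ is the shuffle product of the characters.

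By [8], each block of $FS_n$ is a quotient of an algebra $R_\beta$, and the $1_{\mathbf j}$ project onto the generalized eigenspaces of the Jucys-Murphy elements.

For $1\le r<p$ put
$$\mathbf g_r=(0,1,\dots,r-1,\;p-1,p-2,\dots,r+1,\;r).$$
Let $\mathbf g_r^d$ be obtained by replacing each letter by $d$ copies of itself. For a partition $\eta$ let $\mathbf g_r^\eta$ be the concatenation $\mathbf g_r^{\eta_1}\mathbf g_r^{\eta_2}\cdots$.

In the next theorem, (i) and (iii) come from the classification of irreducible modules in [20], for a convex preorder with $\alpha_r\succ\delta\succ\alpha_0$ for all $r\ne0$. Part (ii) is the Gelfand-Graev character formula of [21].

**Theorem 2.6** *[20], [21] For $1\le r<p$ and each partition $\mu$ there is an irreducible $R_{|\mu|\delta}$-module $L_r(\mu)$ such that the following hold.*

*(i) Each word of $L_r(\mu)$ is a shuffle of $|\mu|$ words of content $\delta$ which begin with $0$ and end with $r$.*

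*(ii) The multiplicity of $\mathbf g_r^\eta$ in $L_r(\mu)$ is $\langle\ell_\mu,h_\eta\rangle\prod_j(\eta_j!)^p$.*

*(iii) For each multipartition $\boldsymbol\mu=(\mu^1,\dots,\mu^{p-1})$ of $d$, the module $L(\boldsymbol\mu)=L_1(\mu^1)\circ\dots\circ L_{p-1}(\mu^{p-1})$ is irreducible. Every other irreducible $R_{d\delta}$-module has a word with an initial segment of content $k\delta+\alpha_r+\alpha_{r+1}+\dots+\alpha_s$, where $k\ge0$ and $1\le r\le s<p$.*

Consider a shuffle of words as in (i), possibly with different last letters. The content $\sum b_r\alpha_r$ of any initial segment satisfies
$$b_r\le b_0\quad\text{for all }r.\tag{2}$$
If this content is a multiple of $\delta$, the segment consists of complete words of the shuffle. Moreover, $\mathbf g_r^d$ is a shuffle of $d$ such words only if all of them end with $r$. Hence for a multipartition $\boldsymbol\eta$ the word $\mathbf g^{\boldsymbol\eta}=\mathbf g_1^{\eta^1}\cdots\mathbf g_{p-1}^{\eta^{p-1}}$ satisfies
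$$\dim1_{\mathbf g^{\boldsymbol\eta}}L(\boldsymbol\mu)=c(\boldsymbol\mu,\boldsymbol\eta)\prod_{r,j}(\eta^r_j!)^p,\qquad c(\boldsymbol\mu,\boldsymbol\eta)=\prod_r\langle\ell_{\mu^r},h_{\eta^r}\rangle .\tag{3}$$
The numbers $\langle\ell_\mu,h_\eta\rangle$ are weight multiplicities, so the matrix $c$ is unitriangular.

## 3 Cores and tilting characters

Throughout this section we fix a distribution $\nu$ of $N\ge1$ beads with
$$0=n_0\le n_1\le\dots\le n_{p-1}.$$
We call such a distribution *increasing*. Let $\kappa$ be the $p$-core with beads at the levels $0,\dots,n_r-1$ of each runner $r$. Then $\operatorname{ch}T(\kappa)=\chi(\kappa)$. Since runner $0$ is empty, every partition of distribution $\nu$ is $p$-regular with exactly $N$ parts.

Put $\pi=(\nu^+)'$. The runners with at least $c$ beads form the set $S_c=\{p-\pi_c,\dots,p-1\}$. Let $m_i$ be the multiplicity of the part $i$ in $\pi$, so that $m_{p-r}=n_r-n_{r-1}$, and put
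$$Z=GL_{m_1}\times\dots\times GL_{m_{p-1}}.$$
We write the characters of $Z$ in variables $z_c$, one for each part $\pi_c$; those with $\pi_c=i$ belong to $GL_{m_i}$. The set of dominant weights of $Z$ is denoted by $X(Z)$, and its indecomposable tilting modules by $T_Z(\mu)$. We want to compare $X(Z)$ with
$$Y_\nu=\{\lambda\in X_N\mid\nu(\lambda)=\nu,\text{ and no }\gamma\le\lambda\text{ satisfies }\nu(\gamma)^+\vartriangleright\nu^+\}.$$

Divide the variables $x_1,\dots,x_N$ into *clusters* of sizes $\pi_1,\pi_2,\dots$, and let
$$A=\mathbb Z[x_1^{\pm1},\dots,x_N^{\pm1}]\,/\,(x_j^p-x_k^p\mid j,k\text{ in the same cluster}).$$
For $j$ in cluster $c$ we identify $z_c$ with $(-1)^{\pi_c-1}x_j^p$. Then $A$ is free over $\mathbb Z[z^{\pm1}]$ on the monomials with exponents in $\{0,\dots,p-1\}$. Define $\theta:K\to A$ by multiplying a character by $\prod_{j<k}(x_j-x_k)$. Thus $\theta\chi(\lambda)=\det(x_j^{b})$, where $b$ runs through the beads of $\lambda$.

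The operators $\mathrm{pr}_\nu$ and $f_r$ are also defined on $A$, by viewing the exponents of a monomial as beads. They are $\mathbb Z[z^{\pm1}]$-linear and commute with $\theta$.

Let $\lambda$ have distribution $\nu$, and take the Laplace expansion of $\theta\chi(\lambda)$ along the clusters. A minor vanishes in $A$ if it involves two beads on the same runner. Since $\nu^+=\pi'$, in each remaining term cluster $c$ receives one bead from every runner in $S_c$. Put
$$v_c=\det(x_j^r)_{j\text{ in cluster }c,\ r\in S_c},\qquad v=\prod_cv_c.$$
It follows that $\theta\chi(\lambda)$ is $\pm v$ times a product of alternants, one for each runner $r$, in the variables $\pm z_1,\dots,\pm z_{n_r}$. For $\lambda=\kappa$ these are Vandermonde determinants. So there is a linear map $\Theta$ from $K_\nu$ to the character ring of $Z$ with
$$\theta(\chi)=\Theta(\chi)\,\theta(\chi(\kappa)),\qquad\Theta(\chi(\lambda))=\pm\prod_r s_{\lambda^{(r)}}(\pm z_1,\dots,\pm z_{n_r}).\tag{4}$$
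Here $\lambda^{(r)}_c+n_r-c$ is the level of the $c$th largest bead on runner $r$, the factors are Weyl characters, and the sign in front of $z_c$ is $(-1)^{\pi_c-1}$.

**Lemma 3.1** *Let $\chi\in K_\nu$.*

*(i) For $\xi\in K$ we have $\Theta(\mathrm{pr}_\nu(\chi\xi))=\Theta(\chi)\,\Theta(\mathrm{pr}_\nu(\chi(\kappa)\xi))$.*

*(ii) $\Theta(\det^p\cdot\chi)=\prod_cz_c^{\pi_c}\cdot\Theta(\chi)$.*

*(iii) $\Theta(f_{\mathbf g_r^d}\,\chi)=(d!)^p\,e_d(z_c\mid\pi_c=p-r)\,\Theta(\chi)$.*

*(iv) If $\nu(\lambda)=\nu$ and some $\gamma\le\lambda$ satisfies $\nu(\gamma)^+\ntrianglelefteq\nu^+$, then $\Theta(\operatorname{ch}T(\lambda))=0$.*

**Proof.** Part (i) holds because multiplication by $\xi$ and $\mathrm{pr}_\nu$ are $\mathbb Z[z^{\pm1}]$-linear on $A$. Part (ii) is clear.

For (iii) it suffices to compute $f_{\mathbf g_r^d}\,v$. Each $f_s$ is a sum of commuting operators, one for each cluster, and each of these has square zero on the elements alternating in that cluster. So $f_s^d/d!$ acts on $d$ distinct clusters in all possible ways. Since $f_sv_c=0$ for $s\ne0$, all later letters have to act on the $d$ clusters chosen by $f_0^d$. It remains to find $f_{\mathbf g_r}v_c$.

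Put $s=p-\pi_c$. First $f_0$ moves a bead from runner $p-1$ to runner $0$. If $s<r$, the letter $s$ later moves this bead to an occupied runner, giving $0$. If $s>r$, the letter $s$ finds runner $s-1$ empty, again giving $0$. If $s=r$, the exponents $r,\dots,p-1$ become $r+1,\dots,p-1,p+r$, and the result is $z_cv_c$. This proves (iii).

For (iv), let $u$ be the nilpotent matrix with one Jordan block for each cluster. By 2.5 and linkage, $T(\gamma)$ is free over the Hopf algebra $F[u]/(u^p)$. Hence so is every summand of $T(\gamma)\otimes Q$, and in particular $T(\lambda)$.

The torus with entries $w_cq,w_cq^2,\dots,w_cq^{\pi_c}$ on cluster $c$ scales $u$ by $q^{\pm1}$. So the restriction of $\operatorname{ch}T(\lambda)$ to this torus is divisible by $1+q+\dots+q^{p-1}$. Taking for $q$ a primitive $p$th root of unity gives a homomorphism $A\to\mathbb C[w^{\pm1}]$ which kills $\theta(\operatorname{ch}T(\lambda))$. This homomorphism is injective on $\mathbb Z[z^{\pm1}]$, and it sends $v$ to a monomial times a product of non-zero Vandermonde determinants. Therefore $\Theta(\operatorname{ch}T(\lambda))=0$. $\diamond$

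**Lemma 3.2** *(i) If $\lambda$ is a partition of distribution $\nu$, then $\operatorname{ch}T(\lambda)$ occurs in some $f_{\mathbf j}\chi(\kappa)$. Hence $\kappa\le\lambda$ for every weight $\lambda$ of distribution $\nu$.*

*(ii) If $\kappa\le\lambda$, then the cell of $\lambda$ contains a weight of distribution $\nu$.*

**Proof.** The partitions of distribution $\nu$ span the subspace $\bigotimes_r\bigwedge^{n_r}\mathbb Q[t]$ of $\mathbb Q\otimes K_\nu$. For $k>0$ the element $(E_{rr}-E_{00})t^k$ lies in the Lie algebra generated by the $f_s$. As $n_0=0$, it multiplies the $r$th factor by the $k$th power sum. The vector $\chi(\kappa)$ is, up to sign, the product of the Vandermonde determinants, so it generates the subspace under these operators. Thus $\operatorname{ch}T(\lambda)$ is a linear combination of the tilting characters $f_{\mathbf j}\chi(\kappa)$, and it occurs in one of them. For an arbitrary weight, apply this to $\lambda+pb$ with $b$ large.

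For (ii), choose a split surjection $T(\kappa)\otimes Q\to T(\lambda)$. The adjoint map $T(\kappa)\to T(\lambda)\otimes Q^*$ has its image in the part $U$ of distribution $\nu$. Hence the surjection factors through $U\otimes Q$. So some summand $T(\gamma)$ of $U$ satisfies $\gamma\le\lambda$, and clearly $\lambda\le\gamma$. $\diamond$

We now bring in the symmetric groups. Give the node $(i,j)$ the residue $j-i+N$ modulo $p$, so that $f_r$ adds nodes of residue $r$. Let $\beta$ be the content of $\kappa$, and let $\lambda$ be a partition of distribution $\nu$ and $p$-weight $d$. Put $R=R_{\beta+d\delta}$, and let $\varepsilon\in R$ be the sum of the $1_{\mathbf{ij}}$ with $\mathbf i$ of content $\beta$ and $\mathbf j$ of content $d\delta$.

Since $D^\kappa$ lies in a block of defect zero, we have
$$\varepsilon D^\lambda\cong D^\kappa\boxtimes M_\lambda$$
for an $R_{d\delta}$-module $M_\lambda$. By 2.2 and Frobenius reciprocity,
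$$\dim1_{\mathbf j}M_\lambda\text{ is the coefficient of }\operatorname{ch}T(\lambda)\text{ in }f_{\mathbf j}\chi(\kappa).\tag{5}$$
In particular $M_\lambda\ne0$ by 3.2(i).

**Proposition 3.3** *Let $\lambda\in Y_\nu$ be a partition. Then $M_\lambda\cong L(\boldsymbol\mu)$ for a multipartition with $\mu^r_1\le m_{p-r}$ for all $r$. Different partitions in $Y_\nu$ give different multipartitions.*

**Proof.** Let $\mathbf j'$ be an initial segment of a word of $M_\lambda$. By (5), some constituent $\operatorname{ch}T(\gamma)$ of $f_{\mathbf j'}\chi(\kappa)$ satisfies $\gamma\le\lambda$. So the distribution reached from $\nu$ by $\mathbf j'$, when rearranged, does not strictly dominate $\nu^+$.

A segment as in 2.6(iii) decreases $n_{r-1}$ by one and increases $n_s$ by one. Since $n_{r-1}\le n_s$, such a segment is excluded. Hence all composition factors of $M_\lambda$ have the form $L(\boldsymbol\mu)$, and (2) holds for the words of $M_\lambda$.

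We claim that in a word $\mathbf{ij}$ of $\varepsilon D^\lambda$, a non-empty final segment of $\mathbf i$ cannot have the same content $\zeta=\sum b_r\alpha_r$ as an initial segment of $\mathbf j$. Otherwise $\beta-\zeta$ is the content of a partition. By the standard formula its $p$-weight is $-\sum_rb_rk_r-\frac12(\zeta,\zeta)$, where $k_r$ is the number of indent minus the number of removable nodes of $\kappa$ of residue $r$. Here $k_0=n_{p-1}+1$, and $k_r=n_{r-1}-n_r$ for $r\ne0$. By (2),
$$\sum_rb_rk_r=b_0+\sum_{r\ge1}(n_r-n_{r-1})(b_0-b_r)>0 .$$
As $(\zeta,\zeta)\ge0$, the weight would be negative. This proves the claim.

Let $H=S_{|\kappa|}\times S_{pd}$. Choose reduced expressions of the form $w=w_1w_2w_3$, with $w_1,w_3\in H$ and $w_2$ of minimal length in $HwH$. If $w_2\ne1$, then $w_2$ interchanges a final segment of the first $|\kappa|$ places with an initial segment of the others. So $\varepsilon\psi_{w_2}\varepsilon$ annihilates $D^\lambda$, by the claim.

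Thus $\varepsilon R\varepsilon$ is the sum of $R_\beta\otimes R_{d\delta}$ and a subspace which annihilates $\varepsilon D^\lambda$ for all partitions $\lambda\in Y_\nu$ of weight $d$. The $\varepsilon R\varepsilon$-modules $\varepsilon D^\lambda$ are non-zero, hence irreducible and pairwise non-isomorphic. Therefore the same is true of the $M_\lambda$.

Finally let $M_\lambda\cong L(\boldsymbol\mu)$ and $a=\mu^r_1$. By 2.6(ii), some word of $M_\lambda$ begins with $\mathbf g_r^a$. Omitting the last $a$ letters of $\mathbf g_r^a$ gives a segment which changes $(n_{r-1},n_r)$ into $(n_{r-1}+a,n_r-a)$ and fixes the other entries. By the first paragraph, $a\le n_r-n_{r-1}$. $\diamond$

**Theorem 3.4** *There is an isomorphism of preordered sets $Y_\nu\to X(Z)$, $\lambda\mapsto\bar\lambda$, such that for all weights $\lambda$ of distribution $\nu$*
$$\Theta(\operatorname{ch}T(\lambda))=\begin{cases}\operatorname{ch}T_Z(\bar\lambda)&\text{if }\lambda\in Y_\nu\\0&\text{otherwise.}\end{cases}$$
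*Moreover, if $\gamma\le\lambda$ and $\lambda\in Y_\nu$, then $\nu(\gamma)^+\trianglelefteq\nu^+$.*

**Proof.** The vanishing outside $Y_\nu$ follows from 3.1(iv).

For a multipartition $\boldsymbol\mu$ put $t(\boldsymbol\mu)=\prod_rt_{(\mu^r)'}(z_c\mid\pi_c=p-r)$. This is zero unless $\mu^r_1\le m_{p-r}$ for all $r$. The remaining $t(\boldsymbol\mu)$ are the distinct indecomposable polynomial tilting characters of $Z$. Put $\tilde t(\boldsymbol\mu)=\Theta(\operatorname{ch}T(\lambda))$ if $\boldsymbol\mu$ comes from a partition $\lambda\in Y_\nu$ as in 3.3, and $\tilde t(\boldsymbol\mu)=0$ otherwise.

We compute $\Theta(f_{\mathbf g^{\boldsymbol\eta}}\chi(\kappa))$ by (3) and (5), and also by 3.1(iii). After cancelling the factorials we obtain
$$\sum_{\boldsymbol\mu}c(\boldsymbol\mu,\boldsymbol\eta)\,\tilde t(\boldsymbol\mu)=\prod_re_{\eta^r}(z_c\mid\pi_c=p-r)=\sum_{\boldsymbol\mu}c(\boldsymbol\mu,\boldsymbol\eta)\,t(\boldsymbol\mu).$$
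The second equality holds because $e_\eta=\sum_\mu\langle\ell_\mu,h_\eta\rangle t_{\mu'}$, by 2.2(i). Since $c$ is invertible, $\tilde t=t$.

Together with 3.3, this gives the required bijection between the partitions in $Y_\nu$ and the polynomial weights in $X(Z)$. The set $Y_\nu$ is stable under $\lambda\mapsto\lambda\pm p$, and all exponents in 3.1(ii) are positive. So the bijection extends to $Y_\nu\to X(Z)$. The last assertion of the theorem now follows from 3.1(iv).

It remains to compare the preorders. Let $\lambda,\mu\in Y_\nu$, and suppose that $T(\lambda)$ is a summand of $T(\mu)\otimes Q$. By 3.1(i), $\operatorname{ch}T_Z(\bar\lambda)$ occurs in
$$\operatorname{ch}T_Z(\bar\mu)\cdot\Theta(\mathrm{pr}_\nu\operatorname{ch}(T(\kappa)\otimes Q)).$$
By what we have proved, the second factor is a tilting character of $Z$. Hence $\bar\mu\le\bar\lambda$.

Conversely let $\bar\mu\le\bar\lambda$. After replacing $\lambda$ by $\lambda+pb$ with $b$ large, $\operatorname{ch}T_Z(\bar\lambda)$ occurs in the product of $\operatorname{ch}T_Z(\bar\mu)$ with some $\prod_re_{\eta^r}(z_c\mid\pi_c=p-r)$. By 3.1(iii), $\operatorname{ch}T(\lambda)$ then occurs in $f_{\mathbf g^{\boldsymbol\eta}}\operatorname{ch}T(\mu)$. Hence $\mu\le\lambda$. $\diamond$

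On cells the bijection is easy to describe. Let $\mu\in X(Z)$. For each $c$ there is a unique set $B_c$ consisting of one position on each runner in $S_c$, which lies within $p$ consecutive integers and whose levels add up to
$$\mu_c+\sum_{r\in S_c}(n_r-c).$$
We call $\mu$ *separated* if $\min B_c>\max B_{c+1}$ for all $c$. This inequality is automatic when $\pi_c=\pi_{c+1}$. So every weight becomes separated after twisting by suitable determinants of the factors of $Z$, and this does not change its cell.

**Proposition 3.5** *If $\mu$ is separated and $\lambda$ is the weight with beads $\bigcup_cB_c$, then $\lambda\in Y_\nu$ and $\bar\lambda=\mu$.*

**Proof.** Let $\gamma\in Y_\nu$ satisfy $\bar\gamma=\mu$. By 3.4, the coefficient of $\operatorname{ch}T(\gamma)$ in any $\chi\in K_\nu$ equals the coefficient of $\operatorname{ch}T_Z(\mu)$ in $\Theta(\chi)$. By (4), the weight $\sum_r\lambda^{(r)}=\mu$ occurs in $\Theta(\chi(\lambda))$ and dominates all its other weights. Hence $\operatorname{ch}T(\gamma)$ occurs in $\chi(\lambda)$, and so $\gamma\trianglelefteq\lambda$. Taking $\chi=\chi(\gamma)$ shows in the same way that $\sum_r\gamma^{(r)}\trianglerighteq\mu$.

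Let $C_c$ consist of the $c$th largest beads of $\gamma$ on the runners in $S_c$. The last inequality says that the sum of the positions in $C_1\cup\dots\cup C_c$ is at least that for $B_1\cup\dots\cup B_c$. The latter set consists of the largest beads of $\lambda$, and $\gamma\trianglelefteq\lambda$. So equality holds for every $c$, and $C_1\cup\dots\cup C_c$ consists of the largest beads of $\gamma$.

Using $\gamma\trianglelefteq\lambda$ again, we get $\max C_c\le\max B_c$. On each of its runners, $B_c$ has the largest position not exceeding $\max B_c$. Since $B_c$ and $C_c$ have the same sum, they are equal. Thus $\gamma=\lambda$. $\diamond$

**Example.** Take $p=3$ and $\nu=(0,2,3)$. Then $\kappa=(4,2^2,1^2)$ and $\pi=(2,2,1)$, so $Z$ has the factors $GL_2$ and $GL_1$. For $\mu=(4,1;0)$ we find $B_1=\{13,11\}$, $B_2=\{5,4\}$ and $B_3=\{2\}$. Hence $\mu$ corresponds to $\lambda=(9,8,3^2,2)$.

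## 4 Cells and prime ideals for general linear groups

A weight is called *regular* if no $p$ of its coordinates are equal. The coordinates of $\lambda\in X_N$ can be divided in a unique way into those of a regular weight $\lambda^\circ\in X_{N-pa}$ and $p$ copies of those of a weight $\lambda^\bullet\in X_a$. We write $a=a(\lambda)$. By convention $X_0$ consists of one regular weight.

**Proposition 4.1** *If $\mu\le\lambda$, then $a(\mu)\ge a(\lambda)$. If $a(\mu)=a(\lambda)$, then $\mu\le\lambda$ if and only if $\mu^\circ\le\lambda^\circ$ and $\mu^\bullet\le\lambda^\bullet$.*

**Proof.** Adding constants to the weights, we see that it suffices to prove the assertions for $\preceq$ and for partitions with exactly $N$ parts. For an arbitrary partition $\gamma$ define $\gamma^\circ$ and $\gamma^\bullet$ using its non-zero parts, and write $\ell^\gamma$ for $\ell_{\gamma'}$. Steinberg's tensor product theorem gives
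$$\ell^\gamma=\ell^{\gamma^\circ}\cdot(\ell^{\gamma^\bullet})^{\rm Fr},$$
where Fr raises the variables to their $p$th powers. The coproduct is multiplicative and commutes with Fr. So by 2.3(ii), we have $\mu\preceq\lambda$ if and only if $\ell^\mu$ occurs in
$$\ell^\gamma\cdot(\ell^\eta)^{\rm Fr}=\ell^{\gamma^\circ}\cdot(\ell^{\gamma^\bullet}\ell^\eta)^{\rm Fr}$$
for some $\gamma\preceq\lambda^\circ$ and $\eta\preceq\lambda^\bullet$. This proves the "if" part.

Conversely, such an occurrence implies $\mu^\circ=\gamma^\circ$. Since $\gamma$ has at most $N-pa(\lambda)$ parts, we get $a(\mu)\ge a(\lambda)$. If equality holds, then $\gamma^\bullet$ is empty, so $\gamma=\mu^\circ$ and $\eta=\mu^\bullet$. $\diamond$

In particular, every weight above a regular weight is regular. We call a prime of $X_N$ *regular* if it contains a regular weight; it is then generated by its regular weights. Let $\mathcal P_N$ be the set of primes of $X_N$.

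**Theorem 4.2** *The maps of 3.4 and 4.1 induce a bijection*
$$\mathcal P_N\;\longleftrightarrow\coprod_{m_1+2m_2+\dots+pm_p=N}\mathcal P_{m_1}\times\dots\times\mathcal P_{m_p}.$$
*The regular primes are those with $m_p=0$.*

**Proof.** Let $\Phi$ be a prime. By 4.1, the weights in $\Phi$ with a given value $a$ of $a(\lambda)$ generate $\Phi$ if and only if $a$ is the least value occurring. Also by 4.1, the primes with least value $a$ correspond to the pairs consisting of a regular prime of $X_{N-pa}$ and a prime of $X_a$. We put $m_p=a$. It remains to treat regular primes, and we may assume $N\ge1$.

Let $\Phi$ be regular. By 2.4 it contains $\sigma_N$, which has an empty runner. Among the partitions $\nu(\lambda)^+$ with $\lambda\in\Phi$, choose one which is maximal and dominates $\nu(\sigma_N)^+$. It has fewer than $p$ parts. By (1), its increasing rearrangement $\nu$ occurs in $\Phi$.

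By 3.2(i), $\Phi$ contains the corresponding core $\kappa$. Every element of $\Phi$ has a common upper bound with $\kappa$ in $\Phi$. So by 3.2(ii), $\Phi$ is generated by its weights of distribution $\nu$. These lie in $Y_\nu$, by maximality.

Conversely, a prime generated by weights in $Y_\nu$ is regular. By the last assertion of 3.4 it determines $\nu$. Hence the regular primes correspond to the pairs consisting of an increasing distribution $\nu$ and a prime of $Y_\nu$. Since $Y_\nu\cong X_{m_1}\times\dots\times X_{m_{p-1}}$ by 3.4, the result follows. $\diamond$

We now attach a symbol to each prime. The set $X_N$ is itself a prime, and its symbol consists of $N$ copies of $(1,1,\dots)$. Any other prime corresponds by 4.2 to a tuple $(\Phi_1,\dots,\Phi_p)$. Its symbol consists of the sequences $(i,a_1,a_2,\dots)$, where $1\le i\le p$ and $(a_1,a_2,\dots)$ runs through the symbol of $\Phi_i$. The proof below shows that this recursion terminates.

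**Theorem 4.3** *The symbol gives a bijection from the primes of $X_N$, and hence from the prime thick tensor ideals of tilting modules for $GL_N$, to the symbols of degree $N$. Regular primes correspond to regular symbols. The cells of $X_N$, identified with the primes they generate, correspond to the symbols without repeated sequences.*

**Proof.** We use induction on $N$. For $N\le1$ there is one prime and one symbol, so let $N\ge2$.

If $m_1\ne N$ in 4.2, then all $m_i$ are less than $N$. If $m_1=N$, then $Z=GL_N$, the consecutive parts of $\kappa$ differ by $p-1$, and by 3.5 the weight $\gamma\in X(Z)$ corresponds to $\kappa+p\gamma$. The prime $X_N$ has $m_1=N$ and $\Phi_1=X_N$.

Suppose that, starting from a prime $\Phi$, the case $m_1=N$ occurs $k$ times in succession. Then $\Phi$ contains a weight with $\lambda_j-\lambda_{j+1}\ge p^k-1$ for all $j<N$. If this happens for every $k$, then $\Phi=X_N$, because $\mu\le\mu+\eta$ for all $\eta\in X_N$.

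Thus the primes other than $X_N$ correspond bijectively to the following data: an integer $k\ge0$, a tuple $(m_1,\dots,m_p)$ with $m_1\ne N$, and primes $\Phi_i\in\mathcal P_{m_i}$. The symbols with some entry different from $1$ are described by the same data, with symbols of degree $m_i$ in place of the $\Phi_i$. Here $k$ is the number of initial places in which all sequences have the entry $1$. By induction we obtain the bijection. The assertion on regularity follows from 4.2.

A prime is generated by one cell if and only if it has a greatest element, and this holds if and only if it holds for all $\Phi_i$. It is true for $X_1$. It is false for $X_m$ with $m\ge2$. Indeed, the $k$th Steinberg module is tilting and is projective for the $k$th Frobenius kernel, so all tilting modules in the ideal it generates have dimension divisible by $p^k$. The last assertion now follows by the same induction. $\diamond$

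Proposition 3.5 and the map $(\lambda^\circ,\lambda^\bullet)\mapsto\lambda$ produce explicit generators of a prime from generators of the $\Phi_i$.

**Example.** We omit the final entries $1$ of a sequence. For $GL_2$ the cell with symbol $\{(1^k,2)\}$ is given by $p^k-1\le\lambda_1-\lambda_2\le p^{k+1}-2$. The only other prime is $X_2$. For $p=3$, the weight $(9,8,3^2,2)$ in the previous example therefore lies in the cell with symbol $\{(2,1,2),(1)\}$.

## 5 Inductive systems and JS-partitions

Fix $k\ge1$. We write a partition as $\lambda=(\gamma,\tau)$, where the *head* $\gamma\in X_k$ consists of the first $k$ parts and the *tail* $\tau$ of the others.

**Lemma 5.1** *If $(\gamma,\tau)\preceq(\tilde\gamma,\tilde\tau)$, then $|\tau|\le|\tilde\tau|$. If $|\tau|=|\tilde\tau|$, then $(\gamma,\tau)\preceq(\tilde\gamma,\tilde\tau)$ if and only if $\tau=\tilde\tau$ and $\gamma\preceq\tilde\gamma$.*

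**Proof.** Take $N$ large, and let $Q$ be a polynomial tilting module. In every weight of $T(\gamma,\tau)\otimes Q$, the last $N-k$ coordinates have sum at least $|\tau|$. This gives the first assertion.

By 2.2(iii), the weight spaces for which this sum equals $|\tau|$ form the module $(T(\gamma)\otimes Q_0)\boxtimes T(\tau)$. Here $Q_0$ is a polynomial tilting module for $GL_k$, and every such module arises in this way. A summand $T(\tilde\gamma,\tilde\tau)$ contributes $T(\tilde\gamma)\boxtimes T(\tilde\tau)$ if $|\tilde\tau|=|\tau|$, and nothing otherwise. Comparing summands gives the second assertion. $\diamond$

Let $\mathbf a$ be a regular symbol of degree $k\ge1$, and let $\Pi_{\mathbf a}$ be the corresponding prime of $X_k$. For a $p$-regular partition $\tau$, possibly empty, let $\Phi(\mathbf a,\tau)$ be the closed set of $p$-regular partitions generated by
$$\{(\gamma,\tau)\mid\gamma\in\Pi_{\mathbf a}\text{ regular},\ \gamma_k>\tau_1\}.$$

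**Theorem 5.2** *The sets $\Phi(\mathbf a,\tau)$ are pairwise distinct, and they are exactly the proper indecomposable inductive systems. Every inductive system is a finite union of indecomposable ones.*

**Proof.** We first reduce to primes. Any given partition $\mu$ is contained in the core $\sigma_N$ for large $N$. If $\mu$ is $p$-regular, then $\mu\preceq\sigma_N$, since the restriction of $D^{\sigma_N}=S^{\sigma_N}$ has the Specht factor $S^\mu$. Hence the set of all $p$-regular partitions is a prime. By 2.4 it also follows that the partitions in a proper system have a bounded number of parts (cf. [3]).

Apply Dickson's lemma to the differences of consecutive parts, and use $\mu\preceq\mu+\eta$. We find that in any infinite sequence from a proper system some term lies below a later one. So the closed subsets of a proper system satisfy the descending chain condition.

A non-empty closed set which is not prime contains two elements without a common upper bound in the set. It is then the union of two smaller closed sets. Hence every proper system is an irredundant finite union of primes. These are infinite, since the system has no maximal elements. An infinite prime is clearly an indecomposable inductive system. Thus the indecomposable systems are exactly the infinite primes, and the last assertion is proved.

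By 5.1, $\Phi(\mathbf a,\tau)$ is an infinite prime, and its members have at most $k+|\tau|$ parts. The number $k$ is the largest index for which the $k$th parts of its members are unbounded. By 5.1 again, $\tau$ is the only tail of maximal size, and the heads occurring with this tail generate $\Pi_{\mathbf a}$. So $\Phi(\mathbf a,\tau)$ determines $\mathbf a$ and $\tau$.

Now let $\Phi$ be a proper infinite prime, and let $k$ be the largest index for which $\lambda_k$ is unbounded on $\Phi$. The tails have bounded size. By 5.1 there is only one tail $\tau$ of maximal size, and $\Phi$ is generated by its members $(\gamma,\tau)$. Each of these lies below others with arbitrarily large $\gamma_k$, since $\lambda_k+\lambda_{k+1}+\cdots$ is monotone for $\preceq$ and unbounded on $\Phi$.

The heads $\gamma$ therefore generate a regular prime of $X_k$. By 4.3 it equals $\Pi_{\mathbf a}$ for a regular symbol $\mathbf a$, and we have $\Phi\subseteq\Phi(\mathbf a,\tau)$.

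For the reverse inclusion, let $\gamma\in\Pi_{\mathbf a}$ be regular with $\gamma_k>\tau_1$. Choose members $(\gamma^j,\tau)\in\Phi$, $j\ge1$, with $\gamma\le\gamma^j$ and $\gamma^j_k\to\infty$. Passing to a subsequence, we may assume that each difference $\gamma^j_i-\gamma^j_{i+1}$ is non-decreasing in $j$. Choose $b$ with $\gamma\preceq\gamma^1+b$. For large $j$ the weight $\gamma^j-(\gamma^1+b)$ is a partition, so
$$\gamma\preceq\gamma^1+b\preceq\gamma^j .$$
By 5.1 we conclude that $(\gamma,\tau)\in\Phi$. $\diamond$

**Corollary 5.3** *The non-zero primitive ideals of $FS_\infty$ are the ideals corresponding to the systems $\Phi(\mathbf a,\tau)$. Every proper semiprimitive ideal is a finite intersection of primitive ideals.*

**Proof.** By 2.1 and 5.2 it suffices to show that a proper semiprimitive ideal $I$ is primitive if and only if its system $\Phi$ is indecomposable. A primitive ideal is not the intersection of two larger ideals, which gives one implication.

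If $\Phi$ is indecomposable, it is generated by a chain $\lambda^1\prec\lambda^2\prec\cdots$. By Frobenius reciprocity we can choose primitive idempotents $\varepsilon_j\in FS_{|\lambda^j|}$ belonging to $D^{\lambda^j}$, with $\varepsilon_j\varepsilon_{j+1}=\varepsilon_{j+1}\varepsilon_j=\varepsilon_{j+1}$. No $\varepsilon_j$ lies in $I$, so $I$ and the elements $1-\varepsilon_j$ generate a proper left ideal.

Hence there is an irreducible module whose annihilator $I'$ contains $I$ and none of the $\varepsilon_j$. The system of $I'$ is contained in $\Phi$ and contains all the $\lambda^j$. So $I'=I$ by 2.1. $\diamond$

**Example.** For $1\le a<p$, the system $\Phi(\{(a)\},\emptyset)$ is generated by the partitions with $a$ parts and $\lambda_1-\lambda_a\le p-a$. For $p>2$ these are the minimal systems of [3]. For $p=2$, the system $\Phi(\{(1,2)\},\emptyset)$ is generated by the basic spin modules. The symbol consisting of $k$ copies of $(1)$, with $\tau=\emptyset$, gives all $p$-regular partitions with at most $k$ parts.

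We conclude by showing that the modules with irreducible restriction already account for all regular symbols. For normal and good nodes we use the definitions in [6, §2]. We need three facts recalled there:

- If $A$ is a good node of $\lambda$, then $\lambda\setminus A$ is $p$-regular.
- If $A$ is normal and $\lambda\setminus A$ is $p$-regular, then $\lambda\setminus A\preceq\lambda$.
- The JS-partitions are those with exactly one normal node.

**Proposition 5.4** *For $N\ge1$, every cell of regular weights in $X_N$ contains a JS-partition with $N$ parts. Consequently each system $\Phi(\mathbf a,\emptyset)$ is generated by JS-partitions.*

**Proof.** We view regular weights as partitions with $N$ parts, adding multiples of $p$ to all parts when necessary.

Let $A$ be a good node of $\lambda$ and $\mu=\lambda\setminus A$. Then $\mu\le\lambda$. The duality $\gamma^*=(-\gamma_N,\dots,-\gamma_1)$ preserves $\le$. It reverses the order of the rows and interchanges removable and indent nodes. Since $A$ is the lowest normal node of its residue, the removable nodes of this residue below $A$ can be matched with distinct indent nodes of this residue, each lying between $A$ and its partner. So $A$ becomes a normal node of $\mu^*$, and its removal gives $\lambda^*$. Hence $\lambda^*\le\mu^*$, and $\lambda$ and $\mu$ lie in the same cell.

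Fix a residue $\alpha$. Keep removing good nodes, subject to the rule that a good node of residue $\alpha$ may be removed only if there are at least two normal nodes of that residue. If the process stops, it does so at a weight with exactly one normal node, that is, at a JS-partition.

Suppose it does not stop, and let row $j$ be the first row which is shortened infinitely often. Then nodes of all residues are removed from this row infinitely often. A good node in the first row is the only normal node of its residue, so the rule gives $j>1$.

Eventually the rows above $j$ are fixed and longer than row $j$. Let $B$ be the indent node of the block of equal parts ending in row $j-1$. This block has fewer than $p$ rows, so its removable node has a residue different from that of $B$. Hence a node of row $j$ with the residue of $B$ is never normal, a contradiction.

The second assertion follows because the defining congruences for JS-partitions [6, 2.2] are unchanged when a constant is added to all parts. $\diamond$
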